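\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\LB}{\mathcal{B}}
\newcommand{\rC}{\mathsf{C}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Varadhan's formula for the heat kernel of\\ Liouville Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garban, Rhodes and Vargas constructed the heat kernel $\p_t$ of Liouville Brownian motion and showed that the intrinsic metric of its Dirichlet form is zero. We prove that the short time behaviour of $\p_t$ nevertheless gives the Liouville quantum gravity metric $D$. For every $\gamma\in(0,2)$, almost surely, $-t^{1/(d-1)}\log \p_t(x,y)$ converges locally uniformly to a deterministic positive multiple of $D(x,y)^{d/(d-1)}$, where $d$ is the Hausdorff dimension of $D$. The order of $\log\p_t(x,y)$ was previously known up to a factor $t^{o(1)}$ for general $\gamma$, and up to powers of $\log(1/t)$ for $\gamma=\sqrt{8/3}$.

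We also obtain the decay rate of the massive Liouville Green kernels, and we show that Liouville Brownian motion conditioned to leave a disc in a short time follows a geodesic of $D$.
\end{abstract}

\section{Introduction}

Liouville Brownian motion is the diffusion attached to the formal metric tensor $e^{\gamma X(z)}dz^2$ of two-dimensional Liouville quantum gravity. Here $\gamma\in(0,2)$ and $X$ is a massive Gaussian Free Field (GFF) on $\R^2$. The volume form is the Gaussian multiplicative chaos
\[
M(dz)=e^{\gamma X(z)-\frac{\gamma^2}{2}\E[X(z)^2]}\,dz .
\]
The process, built in \cite{GRV1,Ber}, is $\LB_t=B_{F^{-1}(t)}$, where $B$ is a planar Brownian motion and $F$ is its additive functional with Revuz measure $M$.

In \cite{GRV2}, Garban, Rhodes and Vargas identified the Dirichlet form of $\LB$ and proved that its resolvent is strong Feller. They deduced that the semigroup and the resolvent have densities with respect to $M$: the \emph{Liouville heat kernel} $\p_t(x,y)$ and the \emph{massive Liouville Green kernels} $G_\lambda(x,y)$. One of their aims was to extract a distance from the process. On a Riemannian manifold this is achieved by Varadhan's formula $-2t\log \p_t(x,y)\to\dist(x,y)^2$ \cite{Var}. For a general Dirichlet form the usual candidate is the intrinsic metric, but it is shown in \cite{GRV2} that here it vanishes identically.

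The Liouville metric $D$ has since been constructed by other means \cite{DDDF,GM2}. It is defined up to a deterministic factor, and its Hausdorff dimension is a number $d=d_\gamma>2$ \cite{DG1,GP}. Our main result expresses the heat kernel in terms of this metric. For $\kappa>0$, put
\begin{equation}\label{defI}
I_t(\rho)=\sup_{\lambda>0}\big(\kappa\rho\lambda^{1/d}-\lambda t\big)=\mathfrak c\,\Big(\frac{\rho^d}{t}\Big)^{\frac1{d-1}},\qquad \mathfrak c=(d-1)\Big(\frac{\kappa}{d}\Big)^{\frac d{d-1}} .
\end{equation}

\begin{theorem}[Varadhan's formula]\label{th:heat}
For each $\gamma\in(0,2)$ there is a deterministic $\kappa\in(0,\infty)$ with the following property. Almost surely in $X$, for all $R>0$ and $\eta\in(0,1)$, there is $\rC<\infty$ such that for $x,y\in B(0,R)$ and $t\in(0,\frac12]$,
\[
t^{\rC}\,e^{-(1+\eta)I_t(D(x,y))}\le \p_t(x,y)\le t^{-\rC}\,e^{-(1-\eta)I_t(D(x,y))}.
\]
In particular, locally uniformly in $(x,y)$,
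\[
\lim_{t\to0}\ -t^{\frac1{d-1}}\log\p_t(x,y)=\mathfrak c\,D(x,y)^{\frac d{d-1}} .
\]
\end{theorem}

As in \cite{GRV2}, we reach the heat kernel through the resolvent. Let $\tau(x,\rho)$ be the time at which $\LB$ leaves the open $D$-ball of centre $x$ and radius $\rho$.

\begin{theorem}[Green kernels and exit times]\label{th:green}
With the same $\kappa$, almost surely in $X$, for all $R,\eta>0$ there is $\rC<\infty$ such that for $x,y\in B(0,R)$, $\rho\le R$ and $\lambda\ge2$,
\[
G_\lambda(x,y)\ge\lambda^{-\rC}e^{-(\kappa+\eta)\lambda^{1/d}D(x,y)},\qquad
E_x\big[e^{-\lambda\tau(x,\rho)}\big]\le\lambda^{\rC}e^{-(\kappa-\eta)\lambda^{1/d}\rho}.
\]
Moreover $\lambda^{-1/d}\log_+(1/G_\lambda)\to\kappa D$ locally uniformly as $\lambda\to\infty$.
\end{theorem}

The next statement answers a question of Gwynne and Miller \cite[Problem 7.15]{GM2}.

\begin{corollary}\label{cor:geo}
Almost surely in $X$, the following holds for every Euclidean disc $U$ and every $x\in U$. Condition $\LB$, started at $x$, to leave $U$ by time $t$. As $t\to0$, the uniform distance from $(\LB_{st})_{s\in[0,1]}$ to the set of constant speed $D$-geodesics from $x$ to $\partial U$ tends to $0$ in probability.
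\end{corollary}

Let us compare with earlier results. Continuity of $\p_t$ and the first off-diagonal bounds, in terms of the Euclidean distance, are due to Maillard, Rhodes, Vargas and Zeitouni \cite{MRVZ} and to Andres and Kajino \cite{AK}. Ding, Zeitouni and Zhang \cite{DZZ} found the exponent: in the notation of \cite{DG1}, $-\log\p_t(x,y)=t^{-1/(d-1)+o(1)}$ for fixed $x\ne y$. The closest work is that of Andres, Kajino, Kavvadias and Miller \cite{AKKM}. On the $\sqrt{8/3}$-quantum sphere, where $d=4$, they bound $-\log\p_t(x,y)$ above and below by $(D(x,y)^4/t)^{1/3}$ times powers of a logarithm. Their proof uses Markov properties of the Brownian map, which have no known analogue for other $\gamma$. Theorem \ref{th:heat} covers all $\gamma$, has no logarithmic loss in the exponent, and shows that the leading constant exists. Near the diagonal, on the other hand, the prefactors in \cite{AK,AKKM} are sharper than ours.

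The proof has three parts.
\begin{enumerate}
\item We tile the plane by squares of Liouville size about $\ell$, and show that most tiles along \emph{every} path see a typical field. It follows that $\lambda^{-1/d}\log(1/G_\lambda)$ is comparable to $D$ (Sections \ref{s:tiles} and \ref{s:crude}).
\item Along some sequence $\lambda\to\infty$, it converges to a multiple of $D$. Otherwise a geodesic could be forced, at every small scale, through two regions in which the ratio takes different values. This would contradict the differentiability of Lipschitz curves (Section \ref{s:rigid}).
\item The tiling carries the estimate from one large value of $\lambda$ to all larger values. A Tauberian argument concludes (Section \ref{s:sharp}).
\end{enumerate}
The uniqueness theorem of \cite{GM2} does not give the second part directly. Adding a constant to the field changes $\lambda$, so subsequential limits need not obey Weyl scaling. The same obstacle is known for Liouville graph distance; see \cite{DD} and \cite[Remark 1.4]{DFGPS}.

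Several ingredients have earlier sources. Covering by cells of critical mass is classical for Schr\"odinger operators \cite{Shen}, and Peierls arguments on such cells are used for the Liouville heat kernel in \cite{DZZ}. Near independence of the GFF in disjoint regions, and the comparison of metrics by going around and across annuli, come from \cite{MQ,GM1,DG3}. Forcing a geodesic through a prescribed region by a Cameron--Martin shift is the idea of \cite{GM2}, and a counting version appears in \cite{DG2}. Convergence to $D$ of rescaled graph distances on certain planar maps has recently been announced in \cite{OAI}; we do not use it.

\subsection{Notations}

We identify $\R^2$ with $\mathbb C$ and write $\D_\rho=B(0,\rho)$. Dyadic squares $S$ are closed, with side $|S|\le1$, centre $z_S$ and parent $S^+$. The open concentric square of side $a|S|$ is $aS$, and $S_0=[-\frac12,\frac12]^2$. The \emph{lattice distance} between two squares of the same side is $\|z_S-z_{S'}\|_\infty/|S|$.

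We use $\Pb,\E$ for the field and $P_x,E_x$ for Brownian motion. The exit time of $B$ from $U$ is $T_U$, and its exit time from the open $D$-ball of centre $x$ and radius $\rho$ is $T(x,\rho)$. Thus $\tau(x,\rho)=F(T(x,\rho))$. Geodesics are parametrised by length. All $\sigma$-fields are completed.

The constants $c,C$ are deterministic and depend only on $\gamma$, unless other parameters are displayed. The letter $\rC$ denotes a finite random constant. It may depend on the field, on the bounded region under study and on auxiliary parameters, but never on $\lambda,\ell,r,t$ or on the points considered. The phrases ``$\lambda$ large'' and ``$\ell$ small'' allow the same dependence. An index is given in Appendix \ref{a:index}.

\section{Liouville metric and massive Green kernels}

\subsection{Background on the Liouville metric}

Let $h$ be a whole-plane GFF, with circle averages $h_r(z)$, normalised by $h_1(0)=0$. Put $Q=\frac2\gamma+\frac\gamma2$ and $\xi=\gamma/d$. To a field $g$ equal to $h$ plus a possibly random continuous function are attached a measure $M_g=\lim \eps^{\gamma^2/2}e^{\gamma g_\eps(z)}dz$ and a metric $D_g$. We use the following facts, from \cite{GM2}, \cite[Theorems 1.7--1.9 and Section 3]{DFGPS} and \cite[Lemma 3.1]{AK}.
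\begin{itemize}
\item[(P1)] $D_g$ is a length metric inducing the Euclidean topology. For $U$ open, $M_g|_U$ and the internal metric $D_g(\cdot,\cdot;U)$ are determined by $g|_U$.
\item[(P2)] For all continuous $f$, $M_{g+f}=e^{\gamma f}M_g$, and $D_{g+f}$ is obtained by weighting $D_g$-length by $e^{\xi f}$.
\item[(P3)] The measure and the metric of $g(z+r\,\cdot)+Q\log r$ are the pull-backs of $M_g$ and $D_g$ under $u\mapsto z+ru$.
\item[(P4)] $M_g$ has full support. For some $\alpha=\alpha(\gamma)>0$, on bounded sets, $D_g(z,w)\le\rC|z-w|^\alpha$ and $M_g(B(z,r))\le\rC r^\alpha$.
\item[(P5)] $D_h$ is proper and $\E[D_h(0,1)]<\infty$. The $D_h$-distance between two disjoint non-trivial continua has all negative moments.
\end{itemize}
We drop the index $g$ when there is no ambiguity. For a square $S$, set
\[
g^S=g(z_S+|S|\,\cdot)-g_{|S|}(z_S),\qquad q(S)=|S|^{\xi Q}e^{\xi g_{|S|}(z_S)} .
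\]
Then $h^S$ has the law of $h$. By (P2) and (P3), passing from $g^S$ to $g$ multiplies distances by $q(S)$, and multiplies masses and Liouville times by $q(S)^d$.

Call $g$ \emph{admissible} if $D_g$ is proper and, on each bounded open set, the law of $g$ modulo constants is absolutely continuous with respect to that of $h$. For instance, $h+f$ is admissible for deterministic $f\in C_c^\infty$.

\begin{lemma}
The massive field $X$ is admissible.
\end{lemma}

\begin{proof}
Let $m_0$ be the mass. The difference of spectral densities $2\pi(|k|^{-2}-(m_0^2+|k|^2)^{-1})$ is that of a continuous Gaussian field with stationary increments. So $X=h+f$ with $f$ continuous and Gaussian.

In a large disc, each of the two fields is its Dirichlet version plus an independent smooth function. The Dirichlet versions are diagonal in the same basis, with variance ratios $\nu_k/(\nu_k+m_0^2)$, where $\nu_k$ are the Dirichlet eigenvalues. As $\sum\nu_k^{-2}<\infty$, the theorems of Kakutani and Cameron--Martin give local absolute continuity.

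By (P5) and the Gaussian tail of $\sup_{2S}|f|$, the variable $D_X(S,\partial(2S))$ has all negative moments when $|S|=1$. By stationarity and Borel--Cantelli, it exceeds $|z_S|^{-1/2}$ for all but finitely many unit dyadic squares. Hence $D_X(0,z)\to\infty$ as $z\to\infty$.
\end{proof}

The measure $M$ of the introduction equals $M_{X+c}$ for a deterministic real $c$, and we take $D=D_{X+c}$. We will prove Theorem \ref{th:green} for all admissible fields, with the same $\kappa$.

\subsection{Background on Green kernels}

Let $g$ be admissible. By (P4), $M$ is locally in the Kato class, so the usual potential theory of $-\frac12\Delta+\lambda M$ applies \cite{BHH,CZ}. A \emph{$\lambda$-solution} in $U$ is a continuous function with $u(z)=E_z[e^{-\lambda F(T_V)}u(B_{T_V})]$ for $z\in V\Subset U$. Let $G^U_\lambda$ be the Green function in $U$, so that $G_\lambda=G_\lambda^{\R^2}$. It is symmetric, increases with $U$ and decreases with $\lambda M$. The function $G_\lambda^U(\cdot,w)$ is a $\lambda$-solution away from $w$, and for $V\subset U$,
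\begin{equation}\label{markov}
G^U_\lambda(z,w)=G^V_\lambda(z,w)+E_z\big[e^{-\lambda F(T_V)}G^U_\lambda(B_{T_V},w)\big].
\end{equation}
Locally uniformly in $z$, the first moment of $F(T_{B(z,\eps)})$ is bounded below and its second moment is bounded above, by (P4) and Kac's formula. The Paley--Zygmund inequality thus gives
\begin{equation}\label{PZ}
\sup_{|z|\le R}E_z\big[e^{-F(T_{B(z,\eps)})}\big]<1 .
\end{equation}

Define the size of a dyadic square by
\[
\sigma(S)=\diam_D(S)+\Big(\sup_{z\in3S}\int_{3S}\log\frac{12|S|}{|z-w|}\,M(dw)\Big)^{1/d},
\]
and call $S$ \emph{$\ell$-light} if $\sigma(S)\le\ell$. Note that $M(S)\le\sigma(S)^d$. After decreasing $\alpha$, (P4) gives $\sigma(S)\le|S|^\alpha$ for all small squares in a bounded set. We put $r_\lambda=\lambda^{-2/(\alpha d)}$. For $\lambda$ large, all such squares of side at most $r_\lambda^{1/2}$ are $\lambda^{-1/d}$-light.

\begin{lemma}\label{l:harnack}
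If $S$ is $\lambda^{-1/d}$-light and $u$ is a positive $\lambda$-solution in $3S$, then $\max_Su\le C\min_Su$.
\end{lemma}

\begin{proof}
Let $V=B(z_S,1.4|S|)$, and let $v\ge u$ be the harmonic function in $V$ with boundary values $u$. Jensen's inequality under the $v$-transform gives
\[
u(z)\ge v(z)\exp\Big(-\lambda\int_VG^V_0(z,w)\frac{v(w)}{v(z)}\,M(dw)\Big).
\]
For $z\in S$ we have $v(w)\le Cv(z)|S|/\dist(w,\partial V)$, and $G_0^V(z,\cdot)$ vanishes linearly at $\partial V$. So the integrand is at most $C\log(12|S|/|z-w|)$, and $u\ge cv$ on $S$. Now apply the classical Harnack inequality to $v$.
\end{proof}

\begin{lemma}\label{l:green}
Let $\lambda$ be large and $r=r_\lambda$. Let all points lie in a fixed bounded set, and assume $B(w,r^{1/2})\subset U$.
\begin{enumerate}
\item[(a)] $G_\lambda(z,w)\le\rC(1+\log_+|z-w|^{-1})$, and $G^U_\lambda(z,w)\ge c$ if $|z-w|\le r^{2/3}$.
\item[(b)] Let $H$ be the hitting time of $\overline B(w,r)$ and $\psi(z)=E_z[e^{-\lambda F(H)};H<T_U]$. Then
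\[
c\,\psi(z)\le1\wedge G^U_\lambda(z,w)\le\rC(\log\lambda)\,\psi(z).
\]
\item[(c)] Every positive $\lambda$-solution in $U$ satisfies $u(z)\ge\lambda^{-\rC}(1\wedge G^U_\lambda(z,w))\,u(w)$. Also
\[
1\wedge G_\lambda(z,y)\ge\lambda^{-\rC}(1\wedge G_\lambda(z,w))(1\wedge G_\lambda(w,y)).
\]
\item[(d)] If $z\in V$, where $V$ is a bounded open set whose $r^{1/2}$-neighbourhood lies in $U$, then
\[
E_z[e^{-\lambda F(T_V)}]\le\lambda^{\rC}\max_{w\in\partial V}\big(1\wedge G^U_\lambda(z,w)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mu_n$ be the maximum of $G_1^{\D_n}(\cdot,w)$ on $\partial B(w,1)$. It bounds this function outside $B(w,1)$. By \eqref{markov} with $V=B(w,2)$ and by \eqref{PZ}, $\mu_n\le C+\vartheta\mu_n$ with $\vartheta<1$ locally uniformly in $w$. So $\mu_n\le\rC$, and \eqref{markov} gives the upper bound.

For the lower bound take $V=B(w,r^{1/2}/4)$. By Jensen's inequality,
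\[
G_\lambda^V(z,w)\ge G_0^V(z,w)\exp\Big(-\lambda\int_V\frac{G^V_0(z,y)G^V_0(y,w)}{G^V_0(z,w)}M(dy)\Big).
\]
One of $|z-y|$, $|y-w|$ is at least $|z-w|/2$, so the integrand is at most $C(G_0^V(z,y)+G_0^V(y,w))$. Since $V\subset 3S$ for a light square $S$ of comparable size, the exponent is bounded.

Part (b) follows from (a) and the Markov property at $H$. For (c), use $u(z)\ge\psi(z)\min_{\overline B(w,r)}u$, part (b) and Lemma \ref{l:harnack}. The same inequality holds for $u=G_\lambda(\cdot,y)$, and we use (a) in place of Lemma \ref{l:harnack} when $|y-w|\le r^{2/3}/2$. For (d), cover $\partial V$ by $\rC r^{-2}$ balls of radius $r$ centred on $\partial V$, and apply (b).
\end{proof}

\section{A tiling adapted to the Liouville geometry}\label{s:tiles}

This section builds the tiling and shows that no path can spend much of its length in atypical tiles.

\subsection{Two auxiliary lemmas}

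The proofs of the next two lemmas are postponed to Appendix \ref{a:lemmas}. Let $\mathcal G$ be the $\sigma$-field generated by $h$ outside $\D_{1/2}$, and let $\mathfrak h$ be the harmonic extension into $\D_{1/2}$ of these values.

\begin{lemma}\label{l:dec}
\begin{enumerate}
\item[(i)] For $Y,p_0>0$ there is $p_1>0$ with the following property. On $\{\sup_{\D_{1/3}}|\mathfrak h|\le Y\}$, the conditional law given $\mathcal G$ assigns probability at least $p_1$ to every event which is determined by $h|_{\D_{1/4}}$ and has probability at least $p_0$.
\item[(ii)] For $a\ge3$ and $\eps>0$ there is $p>0$ with the following property. Let $E$ be determined by the restriction to $aS_0$, with $\Pb(h\notin E)\le p$. If the squares $2aS_1,\dots,2aS_n$ are disjoint, then $\Pb(h^{S_i}\notin E\text{ for all }i)\le\eps^n$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:sparse}
Consider $n$ distinct dyadic squares $S$, of arbitrary sides. Assign to each two squares $S',S''$ of side $|S|$, within lattice distance $A$ of $S$ and at lattice distance at least $40$ from each other. Then at least $c(A)n$ of the assigned squares have pairwise disjoint $10$-fold dilates.
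\end{lemma}

\subsection{Barriers and tiles}

Let $J=10^4$. Fix an admissible field, a level $\ell>0$ and two marked points $x,y$. A \emph{barrier} is a square $\Omega=2jS$, with $S$ dyadic and $j\in\{J,2J\}$, such that
\begin{itemize}
\item the $8j$ dyadic squares of side $|S|$ which meet $\partial\Omega$ are $\ell$-light;
\item $x,y\notin2\Omega$.
\end{itemize}
Nothing is required of the interior of $\Omega$. This lets us bypass the thick points of the field.

A dyadic square $S$ is \emph{covered} if $JS$ lies in a barrier. A \emph{tile} is a maximal covered square, and for each tile $S$ we choose a barrier $\Omega_S\supset JS$. In a bounded set and for $\ell$ small, the tiles have the following properties.
\begin{itemize}
\item[(T1)] If $S,S'$ are tiles and $1000S$ meets $1000S'$, their sides differ by a factor at most $4$. Indeed, if $|S'|\le|S|/8$, the ancestor $S''$ of $S'$ of side $|S|/4$ satisfies $JS''\subset JS$ and is therefore covered. In particular each dilate $1000S$ meets boundedly many others.
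\item[(T2)] A barrier satisfies $\diam_D(\partial\Omega)\le16J\ell$. Hence the visits to $\overline\Omega$ of a geodesic from $x$ to $y$ occur within a time interval of length $16J\ell$. If $\lambda\le\ell^{-d}$, then $G_\lambda(\cdot,y)$ varies on $\partial\Omega$ by a factor at most $C$, by Lemma \ref{l:harnack}.
\item[(T3)] The maximal side of a tile tends to $0$ with $\ell$. If $r\le\ell^{2/\alpha}$, every point outside $B(x,r)\cup B(y,r)$ belongs to a tile, and every tile containing such a point has side at least $r/(200J)$. Indeed, $2JS$ is a barrier whenever $S$ contains the point and $|S|\le r/(100J)$.
\end{itemize}

\subsection{Most tiles along a path are typical}

Given $K\geq1$ and an event $E$, call a tile $S$ \emph{typical} if
\[
g^S\in E\qquad\text{and}\qquad \ell/K\le q(S)\le K\ell .
\]

\begin{proposition}\label{p:tiles}
For each $\eta\in(0,1)$ there are deterministic $K\ge1$ and $p>0$ with the following property. Let $E$ be determined by the restriction to $\D_4$, with $\Pb(h\notin E)\le p$, and let $g$ be admissible. Almost surely, for every $R$, the following holds for all small $\ell$, all $r\le\ell^{2/\alpha}$, all $x,y\in\D_R$ and all continua $\Gamma\subset\D_R\setminus(B(x,r)\cup B(y,r))$. If $N$ tiles meet $\Gamma$, then at most $\eta N+\rC\log(1/r)$ of them are not typical.
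\end{proposition}

\begin{proof}
Let $K_0$ be large. Call a dyadic square $S$ \emph{regular} if:
\begin{itemize}
\item $\sigma(S)\le K_0q(S)$, even when the diameter is computed in the internal metric of $2S$;
\item $M(S')\ge(q(S)/K_0)^d$ for all dyadic $S'\subset S$ of side $|S|/8$;
\item $q(S')/q(S)\in[1/K_0,K_0]$ for the eight neighbours $S'$ of $S$.
\end{itemize}
Call $S$ \emph{anchored} if $q(S')/q(S)\in[1/K_0,K_0]$ for each square $S'\subset250S$ made of four dyadic squares of side $|S|$. These properties are determined by $g^S$ on $5S_0$ and $300S_0$ respectively. For $g=h$ their probabilities tend to $1$ as $K_0\to\infty$. Call $S$ \emph{spoiled} if there are two irregular squares of side $|S|$, within lattice distance $10J$ of $S$, at lattice distance at least $40$ from each other.

\smallskip\noindent\emph{Step 1: a Peierls argument.} An \emph{animal} is a finite family of dyadic squares meeting $\D_R$, with disjoint interiors and connected union, which satisfies (T1). At most $C^n$ animals of size $n$ contain a given square. Call $S$ \emph{bad} if $g^S\notin E$, or $S$ is not anchored, or $S^+$ is spoiled.

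Take $g=h$, and suppose that a fixed animal of size $n$ has more than $\eta n$ bad squares. If half of these are bad for one of the first two reasons, then by (T1) at least $c\eta n$ of those have disjoint dilates $600S$. Otherwise Lemma \ref{l:sparse} gives $c\eta n$ irregular squares with disjoint $10$-fold dilates, out of a list of $Cn$ candidates. By Lemma \ref{l:dec}(ii) the probability is at most $C^n\eps^{c\eta n}$. Here $\eps$ is as small as we wish if $K_0$ is large and $p$ is small.

At most $C(R)4^k$ dyadic squares of side $2^{-k}$ meet $\D_R$, so we can sum over animals. Almost surely there is $n_0$ such that any animal of size $n\ge n_0+k$ containing a square of side $2^{-k}$ has at most $\eta n$ bad squares. This property concerns the field modulo constants in a bounded set, so it holds for every admissible $g$.

The tiles meeting $\Gamma$ form an animal. By (T3), at most $\eta N+\rC\log(1/r)$ of them are bad, and at most $C\log(1/r)$ of them have a marked point in $8JS^+$.

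\smallskip\noindent\emph{Step 2: the value of $q$.} Let $S$ be any other tile. Call \emph{cells} the dyadic squares of side $|S^+|$ within lattice distance $10J$ of $S^+$. Since $S^+$ is not spoiled, all irregular cells lie in one $40\times40$ block. The cells outside this block are regular and form a connected set, which contains a cell within lattice distance $50$ of $S^+$. As $S$ is anchored, every cell $S'$ outside the block satisfies $q(S')/q(S)\in[1/K_1,K_1]$, with $K_1$ depending only on $K_0$.

The parent $S^+$ is not covered, so neither $2JS^+$ nor $4JS^+$ is a barrier. Hence there are cells which are not light at lattice distances $J$ and $2J$ from $S^+$. One of them, $S'$, is outside the block. Then $\ell<\sigma(S')\le K_0K_1q(S)$.

Next, $\Omega_S$ contains $JS$ but not $JS^+$. So its boundary meets $JS^+$, and the light squares along this boundary have side at least $|S|/4$. The boundary is connected and has diameter at least $J|S|$, so it meets a cell $S'$ outside the block. Some dyadic subsquare of $S'$ of side $|S'|/8$ lies in one of these light squares, and therefore has mass at most $\ell^d$. Thus $q(S')\le K_0\ell$. We may take $K=K_0K_1$.
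\end{proof}

\section{Comparison with the Liouville metric up to constants}\label{s:crude}

Throughout this section the field is admissible. Consider a path from $x$ to $y$, with $|x-y|>3r$. Let $t_1$ be its first time in $\overline B(y,r)$, and $t_0$ its last time before $t_1$ in $\overline B(x,r)$. The trace $\Gamma$ of the path on $[t_0,t_1]$ will be called its \emph{core}. Since $D$ is proper, all paths below stay in a bounded set.

\subsection{Following a geodesic}

Let $\zeta$ be a geodesic from $x$ to $y$. For a set of times $\mathcal J$, let $\mathcal J^+$ be its $16J\ell$-neighbourhood in $[0,D(x,y)]$.

\begin{lemma}\label{l:count}
Let $\ell$ be small, $r\le\ell^{2/\alpha}$, and let $N$ tiles meet the core of $\zeta$. Then
\[
N\le CD(x,y)/\ell+\rC\log(1/r).
\]
For each $\eta>0$ and each $\mathcal J$, the number of these tiles visited at a time in $\mathcal J$ is at most
\[
C(\eta)\,|\mathcal J^+|/\ell+\eta N+\rC\log(1/r).
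\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{p:tiles} with $E=\{D(S_0,\partial(2S_0))\ge c(\eta)\}$. A geodesic which visits a typical tile $S$ spends time at least $c(\eta)\ell/K$ in $2S$. By (T2) this happens within $16J\ell$ of the visit. The squares $2S$ have bounded overlap, which proves the second bound. The first is the case $\eta=\frac12$, $\mathcal J=[0,D(x,y)]$.
\end{proof}

\begin{lemma}\label{l:chain}
Let $\lambda$ be large, $\ell=\lambda^{-1/d}$, $r=r_\lambda$, $|x-y|>r^{2/3}$ and $u=G_\lambda(\cdot,y)$. There are times $s_1<\dots<s_n$ in $[t_0,t_1]$ and distinct tiles $S_1,\dots,S_n$ meeting the core such that $s_{i+1}-s_i\le16J\ell$, the tile $S_i$ is visited within time $16J\ell$ of $s_i$, and
\[
u(x)\ge c\,u(\zeta(s_1)),\qquad u(\zeta(s_i))\ge c\,u(\zeta(s_{i+1})),\qquad u(\zeta(s_n))\ge c .
\]
\end{lemma}

\begin{proof}
Among the barriers $\Omega_S$ of the tiles meeting the core, keep those which are maximal for inclusion. They cover the core. If the closures of two of them meet, then so do their boundaries, since otherwise the squares would be nested.

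Put $s_0=t_0$. Given $s_{i-1}$, choose a maximal barrier $\Omega_i=\Omega_{S_i}$ containing $\zeta(s_{i-1})$. If $\zeta(t_1)\in\overline\Omega_i$, stop and set $n=i-1$. Otherwise let $s_i$ be the last time before $t_1$ at which $\zeta$ is in $\overline\Omega_i$. The $\Omega_i$ are distinct, $\zeta(s_i)\in\partial\Omega_i$, and $\partial\Omega_i$ meets $\partial\Omega_{i+1}$. So (T2) gives all the claims except those at the two ends.

Since $x,y\notin2\Omega_i$, the barriers $\Omega_1$ and $\Omega_{n+1}$ have side at most $2r$. Hence $n\ge1$, $|\zeta(s_1)-x|\le4r$ and $|\zeta(s_n)-y|\le4r$. Conclude with Lemmas \ref{l:harnack} and \ref{l:green}(a).
\end{proof}

\subsection{Exit times}

The next lemma turns an estimate at a single scale into an estimate at all scales. We will use it twice.

\begin{lemma}\label{l:exit}
For each $\eta\in(0,1)$ there are $K,p,\theta_0>0$ with the following property. Let $\theta\le\theta_0$ and $\Lambda,\beta>0$. Suppose that, with probability at least $1-p$, the field $h$ satisfies $D(\D_{3/2},\partial\D_2)>K\theta$ and
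\begin{equation}\label{hypexit}
E_z\big[e^{-\Lambda s^dF(T(z,\theta/s))}\big]\le e^{-\beta}\qquad\text{for all }z\in\D_{3/2},\ s\in[1/K,K].
\end{equation}
Then for every admissible field, almost surely, for $x\in\D_R$, $\rho\le R$ and $\lambda$ large,
\[
E_x\big[e^{-\lambda F(T(x,\rho))}\big]\le\lambda^{\rC}\exp\Big(-(1-\eta)\frac\beta\theta\Big(\frac\lambda\Lambda\Big)^{1/d}\rho\Big).
\]
\end{lemma}

\begin{proof}
Let $\eta_1\le\frac14$, take $K,p$ from Proposition \ref{p:tiles} for $\eta_1$, and let $E$ be the event in the statement. Put $\ell=(\Lambda/\lambda)^{1/d}$ and $r=\ell^{2/\alpha}$. Call a point $z$ \emph{slow} if $E_z[e^{-\lambda F(T(z,\theta\ell))}]\le e^{-\beta}$. By scaling, every point of $2S$ is slow when $S$ is a typical tile.

Cut the Brownian path into \emph{steps}. Set $T_0=0$, and let $T_{k+1}$ be the first time after $T_k$ at which $D(B_{T_k},B_\cdot)=\theta\ell$. Let $n$ be the number of steps which start at a slow point and are completed by time $T=T(x,\rho)$. We claim that, for every path,
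\begin{equation}\label{slow}
\rho\le(1+C\eta_1)\,n\theta\ell+\rC\ell\log\lambda .
\end{equation}
Use the marked points $x$ and $y=B_T$. We may assume $|x-y|>3r$, as otherwise $\rho\le C\ell$. Let $N$ tiles meet the core, of which $N'\le\eta_1N+\rC\log\lambda$ are not typical.

Apply Proposition \ref{p:tiles} once more, with $\frac14$ in place of $\eta$. For some $c_2>0$ independent of $\eta_1$, at least $N/2-\rC\log\lambda$ tiles are typical and also satisfy $D(S,\partial(2S))\ge c_2\ell$. The path crosses from $\partial(2S)$ to each such $S$. If $\theta_0\le c_2/10$, it makes at least $c_2/(2\theta)$ complete steps inside $2S$ in doing so. By bounded overlap,
\begin{equation}\label{Nn}
N\le C\theta n+\rC\log\lambda .
\end{equation}

Let $W$ be the union of the closed barriers of the $N'$ atypical tiles. The boundary of a component of $W$ lies in the union of the boundaries of its maximal barriers, and this union is connected. So the $D$-diameters of the boundaries of the components add up to at most $16J\ell N'$.

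Extend the core to $x$ and $y$ by two segments, which have $D$-diameter at most $C\ell$. Follow the resulting path, and jump from its first entrance into a component of $W$ to its last exit from that component. At most $N'+1$ pieces remain. Their Brownian parts run through typical tiles. The displacement along each piece is thus at most $C\ell$ plus $\theta\ell$ times the number of complete steps it contains, and these steps start at slow points. Hence $\rho\le n\theta\ell+C\ell(N'+1)$. With \eqref{Nn} this proves \eqref{slow}.

If $n_k$ counts the slow points among $B_{T_0},\dots,B_{T_{k-1}}$, then $e^{-\lambda F(T_k)+\beta n_k}$ is a supermartingale. Stop it when $n_k$ reaches the lower bound on $n$ given by \eqref{slow}. This happens by time $T$, and the lemma follows on taking $\eta_1$ small.
\end{proof}

\begin{proposition}\label{p:crude}
There are deterministic $0<c_0\le C_0<\infty$ such that for every admissible field, almost surely, for $x,y\in\D_R$, $\rho\le R$ and $\lambda$ large,
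\[
G_\lambda(x,y)\ge\lambda^{-\rC}e^{-C_0\lambda^{1/d}D(x,y)},\qquad E_x\big[e^{-\lambda F(T(x,\rho))}\big]\le\lambda^{\rC}e^{-c_0\lambda^{1/d}\rho}.
\]
\end{proposition}

\begin{proof}
The first bound follows from Lemmas \ref{l:count} and \ref{l:chain}, or from Lemma \ref{l:green}(a) if $|x-y|\le r_\lambda^{2/3}$. For the second, use Lemma \ref{l:exit} with $\eta=\frac12$ and $\Lambda=1$, choosing first $\theta$ and then $\beta$ small. Its hypothesis holds by \eqref{PZ}, applied to $K^{-d}M$.
\end{proof}

\subsection{Subsequential limits}

Set
\[
\Phi^U_\lambda(a,b)=\lambda^{-1/d}\log_+\frac1{G^U_\lambda(a,b)},\qquad \Phi_\lambda=\Phi_\lambda^{\R^2},\qquad c_1=\frac{c_0}{4C_0}.
\]
A pair $(a,b)$ with $a\in U$ is \emph{short in $U$} if $D(a,b)\le c_1D(a,\partial U)$.

\begin{lemma}\label{l:limits}
Almost surely the following statements hold.
\begin{enumerate}
\item[(i)] Every sequence $\lambda\to\infty$ has a subsequence along which $\Phi_\lambda$ converges locally uniformly. Each limit $\tD$ is a geodesic metric with $c_0D\le\tD\le C_0D$.
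\item[(ii)] Let $U$ be bounded and open. Then $\Phi^U_\lambda-\Phi_\lambda\to0$, uniformly over pairs $(a,b)$ which are short in $U$ with $a$ in a compact subset of $U$. The $D$-geodesics and $\tD$-geodesics joining a short pair stay in $U$.
\item[(iii)] Let $\tD$ and $\tD_f$ be limits for the admissible fields $g$ and $g+f$ along the same sequence. If $f\ge0$ on an open set, then $\tD_f$-lengths of paths in this set are at least their $\tD$-lengths. If $f\le0$, the reverse inequality holds.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Proposition \ref{p:crude} and Lemma \ref{l:green}(b) give $c_0D-o(1)\le\Phi_\lambda\le C_0D+o(1)$. By Lemma \ref{l:green}(c), the symmetric function $\Phi_\lambda$ satisfies the triangle inequality up to $o(1)$. These bounds are locally uniform, so subsequential limits exist and are proper metrics.

Let $0<\rho<\tD(a,b)$, and let $V$ be the open $\tD$-ball of centre $a$ and radius $\rho$. By \eqref{markov} and Lemma \ref{l:green}(d), $\tD(a,b)\ge\rho+\tD(\partial V,b)$. Hence $\tD$ has midpoints, and is geodesic.

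(ii) By \eqref{markov} and Proposition \ref{p:crude}, $G_\lambda(a,b)-G^U_\lambda(a,b)\le\lambda^{\rC}e^{-c_0\lambda^{1/d}D(a,\partial U)}$. For a short pair this is negligible compared with the lower bound on $G_\lambda(a,b)$. The claim on geodesics follows from (i).

(iii) This follows from (ii) and the monotonicity of $G^U_\lambda$ in the measure.
\end{proof}

\section{Identification of the limit along a subsequence}\label{s:rigid}

In this section the field is $h$. We claim:

\begin{proposition}\label{p:subseq}
There are deterministic $\kappa\in[c_0,C_0]$ and $\Lambda_n\to\infty$ such that, almost surely, for every $K$,
\[
\Phi^{\D_3}_{s\Lambda_n}(a,b)\to\kappa D(a,b),
\]
uniformly over $s\in[1/K,K]$ and over pairs short in $\D_3$ with $a\in\overline\D_2$.
\end{proposition}

Let $\mathcal N_\lambda(\eps)$ be the event that there are two pairs $(a_i,b_i)$, short in $\D_{1/4}$, with $a_i\in\overline\D_{1/8}$ and $D(a_i,b_i)\ge\eps$, at which the ratio $\Phi_\lambda^{\D_{1/4}}/D$ takes values differing by at least $\eps$. This event is determined by $h|_{\D_{1/4}}$. The main step is the following.

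\begin{lemma}\label{l:rigid}
For every $\eps>0$, $\liminf_{\lambda\to\infty}\Pb(\mathcal N_\lambda(\eps))=0$.
\end{lemma}

We first deduce the proposition, and then prove the lemma in the next two subsections.

\begin{proof}[Proof of Proposition \ref{p:subseq}]
Choose $\Lambda_n\ge n$ with $\Pb(\mathcal N_{\Lambda_n}(1/n))\le2^{-n}$. Almost surely, for each limit $\tD$ along a subsequence of $(\Lambda_n)$, the ratio $\tD/D$ is constant on the pairs short in $\D_{1/4}$ with $a\in\overline\D_{1/8}$.

Take two discs $U_1,U_2\subset\D_{1/8}$ with disjoint closures. In each choose a short pair of distinct points, as a function of $h|_{U_i}$. Let $\kappa_{n,i}$ be the value of $\Phi^{U_i}_{\Lambda_n}/D$ at this pair. Then $\kappa_{n,1}-\kappa_{n,2}\to0$ almost surely. By the Markov property and the Cameron--Martin theorem, the law of $(h|_{U_1},h|_{U_2})$ is equivalent to the product of its marginals. So the difference also tends to $0$ for independent copies, which forces $\kappa_{n,1}$ to concentrate around its median. After extraction, $\kappa_{n,1}$ converges almost surely to a deterministic $\kappa\in[c_0,C_0]$.

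With $\delta=1/100$, it follows that $\Phi_{\Lambda_n}^{\D_{3\delta}}\to\kappa D$ uniformly over pairs short in $\D_{3\delta}$ with $a\in\overline\D_{2\delta}$. Write $h(\delta\,\cdot)+Q\log\delta=h'+Z$, where $h'$ has the law of $h$ and $Z$ is a random constant. The increment $h_{3\delta}(0)-h_1(0)$ is independent of $h'|_{\D_3}$, so $Z$ has a positive conditional density given $h'|_{\D_3}$. By (P3) and Fubini's theorem, the stated convergence holds almost surely for Lebesgue almost every $s>0$. Since $s^{1/d}\Phi^{\D_3}_{s\Lambda}$ increases with $s$, it is locally uniform in $s$.
\end{proof}

\subsection{Forcing a geodesic through two given arcs}

Fix $\eps,w,w'>0$ and write $\mathcal N_\lambda=\mathcal N_\lambda(\eps)$. Choose a countable family of smooth cutoffs $\chi:\R^2\to[0,1]$ with the following property: whenever a compact set lies in an open set $U\subset\D_2$, some $\chi$ equals $1$ on the compact set and has support in $U$. Let $f_1,f_2,\dots$ enumerate the functions $k_1\chi_1-k_2\chi_2$, with $k_1,k_2$ positive integers.

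For the field $h+f$, write $D^\circ_f$ for the internal metric in $\D_3$ and $\Phi^\circ_{f,\lambda}$ for $\Phi_\lambda^{\D_3}$. A \emph{shortcut} for $f$ is a path in $\D_3$, with endpoints $a',b'\in\partial\D_2$, whose $D_{h+f}$-length is at most
\[
\min\big(w,\ D_0^\circ(a',b')-w\big).
\]
We say that $f$ is \emph{$(\lambda,m)$-effective} for $a,b\in\partial\D_2$ if:
\begin{itemize}
\item $|(h,f)_\nabla|+(f,f)_\nabla\le m$ and $D^\circ_f(a,b)\le w$;
\item every shortcut for $f$ contains points $z_1^\pm,z_2^\pm\in\D_1$ with $|z_1^--z_1^+|\ge1/m$ and $1/m\le D^\circ_f(z_i^-,z_i^+)\le w'$, such that the values of $\Phi^\circ_{f,\lambda}/D_f^\circ$ at the two pairs $(z_i^-,z_i^+)$ differ by at least $1/m$.
\end{itemize}
Let $\mathcal R_m$ be the following event. For all $\lambda\ge m$ such that $\mathcal N_\lambda$ occurs, and all $a,b\in\partial\D_2$ with $D_0^\circ(a,b)\ge2w$, one of $f_1,\dots,f_m$ is $(\lambda,m)$-effective for $a,b$. It is determined by $h|_{\D_3}$ and increases with $m$.

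\begin{lemma}\label{l:force}
$\Pb(\mathcal R_m)\to1$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Fix a realisation for which Lemma \ref{l:limits} holds for $h$ and all $h+f_j$. Suppose that every $\mathcal R_m$ fails, with witnesses $\lambda_m,a_m,b_m$. Along a subsequence, $a_m\to a$, $b_m\to b\ne a$, and $\Phi_{\lambda_m}$ converges for all these fields, to $\tD$ and $\tD_{f_j}$. We will find one $f$ which is effective for all large $m$ in the subsequence. This is a contradiction.

\smallskip\noindent\emph{Step 1: two arcs.} Since $\mathcal N_{\lambda_m}$ occurs, there are numbers $\beta_1<\beta_2$ and simple arcs $\omega_1,\omega_2\subset\D_{1/4}$ such that
\begin{equation}\label{lowhigh}
\mathrm{len}_{\tD}(\omega_1)<\beta_1D(\text{ends of }\omega_1),\qquad \tD(\text{ends of }\omega_2)>\beta_2\,\mathrm{len}_D(\omega_2).
\end{equation}
Indeed, take a $\tD$-geodesic for $\omega_1$ and a $D$-geodesic for $\omega_2$. By the triangle inequality, if either arc is cut into finitely many pieces, one piece inherits its property. Because the inequalities are strict, this remains true if a few sufficiently short pieces are discarded. Shortening first $\omega_2$ and then $\omega_1$, we may thus assume that the arcs are disjoint and have $D$-length less than $w/10$. In the same way we find sub-arcs $\omega_i'$, avoiding the ends of $\omega_i$, which still satisfy \eqref{lowhigh}.

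By the Schoenflies theorem there is a simple arc $\omega$ from $a$ to $b$ which runs through $\omega_1$ and then $\omega_2$, and lies in $\D_2$ except for its ends. Let $\omega_*$ be the closure of $\omega\setminus(\omega_1\cup\omega_2)$. Let $V\subset\D_{1/4}$ be an open neighbourhood of $\omega_1'\cup\omega_2'$ whose closure avoids $\omega_*$. Cutting once more, choose sub-arcs of $\omega_i'$, with ends $u_i^\pm$, which satisfy \eqref{lowhigh} and have $D$-length less than
\[
\tfrac12\min\big(w',\ c_1D(\omega_i',\partial V),\ c_1D(\partial\D_2,\partial\D_3)\big).
\]
Suppose that $f\ge0$ on $V$ and $f\le0$ near $\omega_1\cup\omega_2$. By (P2) and Lemma \ref{l:limits}(iii), $D_{h+f}(u_i^-,u_i^+)$ lies between $D(u_i^-,u_i^+)$ and the $D$-length of the sub-arc, and
\begin{equation}\label{ratios}
\tD_f(u_1^-,u_1^+)<\beta_1D_{h+f}(u_1^-,u_1^+),\qquad \tD_f(u_2^-,u_2^+)>\beta_2D_{h+f}(u_2^-,u_2^+).
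\end{equation}
Fix $\eps'>0$, small compared with these distances and with $\beta_2-\beta_1$. We will choose such an $f$ so that each shortcut passes within $D_{h+f}$-distance $2\eps'$ of the four points $u_i^\pm$.

\smallskip\noindent\emph{Step 2: the shift.} Let $A_0\subset A_1\subset A$ be the closed discs of centre $a$ and radii $\rho,2\rho,3\rho$. Define $A_0'\subset A_1'\subset A'$ likewise at $b$. Take $\rho<1/10$ so small that $A$ and $A'$ are disjoint and have $D_0^\circ$-diameter less than $w/10$, and that $\omega$ meets $A$ only before $\omega_1$ and $A'$ only after $\omega_2$. Trim $\omega$, and with it $\omega_*$, to a compact subset of $\D_2$. Do so in such a way that the ends of $\omega$ can be joined to $a$ and $b$, inside $A_0$ and $A_0'$, by paths of $D$-length less than $w/10$.

Write $\omega^\delta$ for the open Euclidean $\delta$-neighbourhood of $\omega$. Choose successively:
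\begin{itemize}
\item $\eps_0<\frac1{20}|u_1^--u_1^+|$ such that, for each $u=u_i^\pm$, the set $\omega\cap B(u,3\eps_0)$ lies in a sub-arc of $\omega_i$ of $D$-length less than $\eps'$;
\item $\eps_1<\min(\rho,\eps_0)$ such that $\overline{\omega^{2\eps_1}}\subset\D_2$ and every path from $A$ to $A'$ in $\overline{\omega^{\eps_1}}$ meets the four balls $B(u,\eps_0)$; this is possible because each $u$ separates $A$ from $A'$ in $A\cup\omega\cup A'$;
\item $k_1$ such that $e^{\xi k_1}D(z,\partial B(z,\eps_1/2))>w$ for all $z\in\D_2$;
\item $\eps_2<\eps_1/2$ such that $e^{\xi k_1}D(z,z')<\eps'$ whenever $z,z'\in\D_2$ and $|z-z'|\le\eps_2$.
\end{itemize}
Let $\chi_1$ equal $1$ on $\overline{\omega^{2\eps_1}}\setminus(\omega^{\eps_2}\cup A_1\cup A_1')$ and vanish on $\omega^{\eps_2/2}\cup A_0\cup A_0'$. Let $\chi_2$ equal $1$ near $\omega_*$ and have support in $\omega^{\eps_2/2}\setminus\overline V$. Put $f=k_1\chi_1-k_2\chi_2$. It has the signs required in Step 1.

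For $k_2$ large, the two or three pieces of $\omega_*$ can be replaced by paths of total $D_{h+f}$-length less than $w/10$. Hence $D_f^\circ(a,b)<w$, and the same holds for $a_m,b_m$ when $m$ is large.

\smallskip\noindent\emph{Step 3: shortcuts follow $\omega$.} If a shortcut visits a point $z\in\overline{\omega^{\eps_1}}\setminus(A\cup A')$, it must leave $B(z,\eps_1/2)$. By the choice of $k_1$ it cannot do so within $\{\chi_1=1\}$. Therefore
\begin{equation}\label{wall}
\text{it meets }\ \omega^{\eps_2}\cap\overline B(z,\eps_1/2).
\end{equation}
In particular, a shortcut avoids $\partial\omega^{\eps_1}\setminus(A\cup A')$.

We claim that it contains a path from $A$ to $A'$, or from $A'$ to $A$, in $\overline{\omega^{\eps_1}}$. Suppose not. Erase the portion between its first and last visits to $A$, and do the same for $A'$ in what remains. No remaining piece has both ends on the same disc, and none can cross $\partial\omega^{\eps_1}$. So their interiors avoid $\omega^{\eps_1}$, and $f\ge0$ along them. Reconnecting the pieces costs at most $w/5$. Thus $D_0^\circ(a',b')$ exceeds the $D_{h+f}$-length of the shortcut by at most $w/5$, contrary to the definition.

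Each shortcut therefore meets $B(u,\eps_0)\cap\overline{\omega^{\eps_1}}$ for the four points $u=u_i^\pm$. By \eqref{wall}, it contains a point $z_i^\pm$ within Euclidean distance $\eps_2$ of $\omega\cap B(u_i^\pm,3\eps_0)$. Then $D_{h+f}(z_i^\pm,u_i^\pm)<2\eps'$ and $|z_1^--z_1^+|\ge\frac12|u_1^--u_1^+|$.

By \eqref{ratios} and $\tD_f\le C_0D_{h+f}$, the values of $\tD_f/D_{h+f}$ at the two pairs $(z_i^-,z_i^+)$ differ by at least $(\beta_2-\beta_1)/2$. These pairs are short in $\D_3$ for $h+f$, and their distances lie in a fixed compact subset of $(0,w']$. By Lemma \ref{l:limits}(ii), $f$ is $(\lambda_m,m)$-effective for $a_m,b_m$ when $m$ is large.
\end{proof}

\subsection{Proof of Lemma \ref{l:rigid}}

Suppose that $\Pb(\mathcal N_\lambda)\ge p_0>0$ for all large $\lambda$. Take $K,p$ from Proposition \ref{p:tiles} for $\eta=\frac12$. Choose $w$ and $Y$ such that, with probability at least $1-p/2$,
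\begin{equation}\label{outer}
D(\partial\D_1,\partial\D_2)>w,\qquad D(\partial\D_2,\partial\D_3)>w,\qquad\sup_{\D_{1/3}}|\mathfrak h|\le Y .
\end{equation}
Let $p_1$ be given by Lemma \ref{l:dec}(i), and put $w'=w\min(c_1,K^{-2}/4)$. By Lemma \ref{l:force} we can fix $m$ such that $\Pb(\mathcal R_m^c\mid\mathcal G)\le p_1/2$ with probability at least $1-p/2$. Let $E$ be the intersection of this event with \eqref{outer}. It is determined by $h$ on $\D_4\setminus\D_{1/2}$, and on $E$,
\begin{equation}\label{cond}
\Pb(\mathcal N_\lambda\cap\mathcal R_m\mid\mathcal G)\ge p_1/2\qquad\text{for all large }\lambda .
\end{equation}

\smallskip\noindent\emph{Step 1: the geodesic meets many good squares.} Let $\zeta:[0,L]\to\R^2$ be a measurably chosen geodesic from $0$ to $1$. Let $\mathcal S_\ell$ be the finite set of dyadic squares with side in $[\ell^{3/\alpha},1/100]$ which meet $\overline\D_{1/2}\setminus\D_{1/4}$. Write $\D^S_\rho=B(z_S,\rho|S|)$. Let $H_S$ be the event that $h^S\in E$, $q(S)\in[\ell/K,K\ell]$ and
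\begin{equation}\label{gain}
D(0,1)\ge D(0,\partial\D_2^S)+D(1,\partial\D_2^S)+2wq(S).
\end{equation}
When $h^S\in E$, every path from $0$ to $1$ which meets $\overline{\D_1^S}$ has length at least the right side of \eqref{gain}. This has two consequences. First, $H_S$ is determined by $h$ outside $\D^S_{1/2}$. Second, $H_S$ occurs whenever $S$ is a typical tile visited by $\zeta$.

By (T2), a crossing of $\overline\D_{1/2}\setminus\D_{1/4}$ by $\zeta$ meets at least $D(\partial\D_{1/4},\partial\D_{1/2})/(16J\ell)$ tiles. So Proposition \ref{p:tiles}, (T3) and Fatou's lemma give, for all small deterministic $\ell$,
\begin{equation}\label{many}
\sum_{S\in\mathcal S_\ell}\Pb(H_S)\ge c/\ell .
\end{equation}

\smallskip\noindent\emph{Step 2: shifting the field.} Let $\mathcal D_\lambda(S)$ be the event that $D(\partial\D_2^S,\partial\D_3^S)>w\ell/K$ and that there are time intervals $I_1,I_2$, inside a common interval of length $wK\ell$, such that:
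\begin{itemize}
\item $\ell/(mK)\le|I_i|\le w\ell/(4K)$ and the Euclidean diameter of $\zeta(I_1)$ is at least $|S|/m$;
\item $\zeta$ maps the ends of each $I_i$ to a pair of points of $\D_1^S$ which is short in $\D_3^S$;
\item the values of $\Phi_\lambda^{\D_3^S}/D$ at these two pairs differ by at least $1/m$.
\end{itemize}
Fix $\ell$ and let $\lambda$ be large. On $H_S$, let $a,b\in\partial\D_2^S$ be points closest to $0$ and to $1$ respectively. By \eqref{gain}, $D(a,b)\ge2wq(S)$. Apply \eqref{cond} to $h^S$, with $\lambda q(S)^d$ in place of $\lambda$. Given $H_S$, with probability at least $p_1/2$, some $f_j$ with $j\le m$ is $(\lambda q(S)^d,m)$-effective for $h^S$ and the rescaled points $a,b$.

On this event, add $f_j((\cdot-z_S)/|S|)$ to $h$. The new distance from $0$ to $1$ is at most
\[
D(0,\partial\D_2^S)+D(1,\partial\D_2^S)+wq(S)\le D(0,1)-wq(S).
\]
Consider the portion of any new geodesic between its first and last points $a',b'$ on $\partial\D_2^S$. The rest of this geodesic lies where the field is unchanged. So the portion has length at most $wq(S)$, and at most $D(a',b')-wq(S)$. By \eqref{outer} it stays in $\D_3^S$. After rescaling it is a shortcut, and hence the shifted field belongs to $\mathcal D_\lambda(S)$.

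The Cameron--Martin density of the shift is at least $e^{-m}$ on the event considered. Summing over $j$ and $S$ and using \eqref{many}, we get
\begin{equation}\label{lowerD}
\liminf_{\lambda\to\infty}\ \sum_{S\in\mathcal S_\ell}\Pb(\mathcal D_\lambda(S))\ge c'/\ell ,
\end{equation}
where $c'>0$ does not depend on $\ell$.

\smallskip\noindent\emph{Step 3: differentiation.} Let $\phi$ be continuous on $[0,L]^2$. Call a time $t$ \emph{$(\delta,\ell)$-irregular} if there are two intervals $[s_i,t_i]\subset[t-\ell/\delta,t+\ell/\delta]\cap[0,L]$, of length at least $\delta\ell$, whose slopes $\phi(s_i,t_i)/(t_i-s_i)$ differ by at least $\delta$. Let $\mathcal X_\ell(\phi)\le L$ be the Lebesgue measure of the set of such times. The conditions are closed, so $\mathcal X_\ell$ is upper semicontinuous in $(L,\phi)$.

Put $\phi_\lambda(s,t)=\Phi_\lambda(\zeta(s),\zeta(t))$ and $\ell'=w\ell/(2K)$. On $\mathcal D_\lambda(S)$, the times $t$ with $I_1\subset[t,t+\ell']$ form a set of measure at least $\ell'/2$. For such $t$, the set $\zeta([t,t+\ell'])$ lies in $\D_3^S$ and has Euclidean diameter between $|S|/m$ and $6|S|$. So a given $t$ arises from at most $C(m)$ squares. By Lemma \ref{l:limits}(ii), for $\lambda$ large all these times are $(\delta,\ell)$-irregular for $\phi_\lambda$, where $\delta$ depends only on $m,K,w$. Since $\mathcal S_\ell$ is finite, \eqref{lowerD} yields
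\begin{equation}\label{lowerX}
\liminf_{\lambda\to\infty}\E[\mathcal X_\ell(\phi_\lambda)]\ge c''>0\qquad\text{for all small }\ell,
\end{equation}
with $c''$ independent of $\ell$.

By Lemma \ref{l:limits}(i), $(L,\phi_\lambda(L\,\cdot,L\,\cdot))$ converges in law along a deterministic sequence. The limit is given by a pseudometric $\phi$ on $[0,L]$ with $\phi(s,t)\le C_0|s-t|$. Kirchheim's theorem \cite{Kir} on Lipschitz maps into metric spaces states that, for almost every $t$, there is a number $v(t)$ with
\[
\phi(s,s')=v(t)|s-s'|+o(|s-t|+|s'-t|).
\]
Such a $t$ is not $(\delta,\ell)$-irregular once $\ell$ is small. As $\E[L]<\infty$, we get $\E[\mathcal X_\ell(\phi)]\to0$ as $\ell\to0$. But \eqref{lowerX} and upper semicontinuity give $\E[\mathcal X_\ell(\phi)]\ge c''$. This contradiction proves the lemma. \qed

\section{Sharp asymptotics}\label{s:sharp}

\subsection{Green kernels and exit times}

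From now on $\kappa$ is the constant of Proposition \ref{p:subseq}.

\begin{lemma}\label{l:local}
Fix $\eta,p>0$ and $K\ge1$. For $\theta$ small enough, and then $\Lambda=\Lambda_n$ large enough, the following holds for $h$ with probability at least $1-p$. We have $K\theta<D(\D_{3/2},\partial\D_2)$, and for all $\lambda\in[K^{-d}\Lambda,K^d\Lambda]$, $a\in\D_{3/2}$ and $\rho\in[\theta/(2K),K\theta]$:
\begin{enumerate}
\item[(i)] $E_a[e^{-\lambda F(T(a,\rho))}]\le e^{-(\kappa-\eta)\lambda^{1/d}\rho}$;
\item[(ii)] $u(a)\ge e^{-(\kappa+\eta)\lambda^{1/d}\rho}\,u(b)$ if $D(a,b)=\rho$ and $u$ is a positive $\lambda$-solution in $\D_4$.
\end{enumerate}
This event is determined by $h|_{\D_4}$.
\end{lemma}

\begin{proof}
For $\theta$ small, with probability at least $1-p/2$ the first inequality holds and all pairs involved are short in $\D_3$. Now combine Proposition \ref{p:subseq} with parts (d) and (c) of Lemma \ref{l:green}, for $U=\D_3$.
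\end{proof}

\begin{proof}[Proof of Theorem \ref{th:green}]
It suffices to treat $\lambda$ large and $\eta$ small. By Lemma \ref{l:local}(i), condition \eqref{hypexit} holds with $\beta=(\kappa-\eta)\Lambda^{1/d}\theta$. Lemma \ref{l:exit} then gives the bound on exit times.

For the Green kernel, we may assume $|x-y|>r_\lambda^{2/3}$. Let $\eta_1,\eta_2>0$. Take $K,p$ from Proposition \ref{p:tiles} for $\eta_2$, and let $E$ be the event of Lemma \ref{l:local}. We may assume $\theta\le1$ and $\Lambda^{1/d}\ge32J/\theta$. We use two tilings, with the same radius $r=r_\lambda$: a fine one at level $\ell_1=\lambda^{-1/d}$ and a coarse one at level $\ell_2=(\Lambda/\lambda)^{1/d}$.

Let $s_1<\dots<s_n$ be given by Lemma \ref{l:chain} for the fine tiling, and let $u=G_\lambda(\cdot,y)$. The gaps are at most $\theta\ell_2/2$. So we can divide $[s_1,s_n]$ into blocks with ends among the $s_i$ and lengths in $[\theta\ell_2/2,\theta\ell_2]$, except that the last block may be shorter. Call a block \emph{good} if it is not the last and starts in a typical coarse tile $S$.

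Since $y\notin JS$, Lemma \ref{l:local}(ii) applies to $u$ after rescaling. Along a good block, $\log u(\zeta(\cdot))$ therefore increases by at most $(\kappa+\eta)\lambda^{1/d}$ times the length of the block. The good blocks contribute at most $(\kappa+\eta)\lambda^{1/d}D(x,y)$ in total.

By Proposition \ref{p:tiles} and Lemma \ref{l:count}, at most $C\eta_2D(x,y)/\ell_2+\rC\log\lambda$ coarse tiles meeting the core are atypical. By (T2), the blocks which start in any one of them lie in a time interval of length $C\ell_2$. Let $\mathcal J$ be the $16J\ell_1$-neighbourhood of the union of the blocks which are not good. Then
\[
|\mathcal J^+|\le C\eta_2D(x,y)+\rC\ell_2\log\lambda .
\]
If $s_i$ lies in such a block, the fine tile $S_i$ is visited at a time in $\mathcal J$. By Lemma \ref{l:count} for the fine tiling, with $\eta_1$, the number of these $s_i$ is at most
\[
\big(C(\eta_1)\eta_2+C\eta_1\big)\lambda^{1/d}D(x,y)+\rC\log\lambda .
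\]
Each of them contributes at most $C$ to the increase of $\log u$. Choose first $\eta_1$ and then $\eta_2$ small. With the two end estimates of Lemma \ref{l:chain}, we obtain
\[
-\log G_\lambda(x,y)\le(\kappa+2\eta)\lambda^{1/d}D(x,y)+\rC\log\lambda .
\]

Finally, Lemma \ref{l:green}(b) and the bound on exit times give $\Phi_\lambda\ge(\kappa-\eta)D-o(1)$ locally uniformly. Hence $\Phi_\lambda\to\kappa D$.
\end{proof}

\subsection{The heat kernel}

We return to the field $X$ and use three results of \cite[Theorems 1.1, 1.2 and Section 5]{AK}.
\begin{itemize}
\item The kernel $\p_t(x,y)$ is jointly continuous and positive.
\item $\p_t(z,y)\le\rC t^{-1}\log(1/t)$ for $t\le\frac12$, $z\in\R^2$ and $y\in\D_R$.
\item The kernel $\p^U_t\le\p_t$ of the process killed outside a bounded open set $U$ is continuous, and is given by its eigenfunction expansion.
\end{itemize}

\begin{lemma}\label{l:near}
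There is $A$ such that, for $t$ small, $\p_s(z,y)\ge1/\rC$ whenever $s\in[t^2,t]$, $y\in\D_R$ and $|z-y|\le t^A$.
\end{lemma}

\begin{proof}
Let $U=\D_{R+2}$. By the expansion, $\p^U_s(y,y)$ decreases in $s$. It is positive for small $s$, and hence for all $s$. By continuity, $\p_s^U(y,y)\ge1/\rC$ for $s\le1$ and $y\in\D_R$.

The expansion also gives $\p_s^U(z,y)=\int G_0^U(z,w)\varphi(w)M(dw)$, where $\varphi=-\partial_s\p^U_s(\cdot,y)$, and
\[
|\varphi|\le Cs^{-1}\sup_w\p^U_{s/2}(w,w)\le\rC s^{-3}.
\]
By (P4), $\int|G_0^U(z,w)-G_0^U(y,w)|M(dw)\le\rC|z-y|^{\alpha'}$ for some $\alpha'>0$. Any $A>6/\alpha'$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:heat}]
By continuity and positivity, it suffices to treat $t$ small. Write $\rho=D(x,y)$.

\smallskip\noindent\emph{Upper bound.} Apply Markov's inequality and Theorem \ref{th:green} at the maximiser in \eqref{defI}. For every $\eta>0$ and all bounded $z,\rho'$, this gives
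\begin{equation}\label{chernoff}
P_z\big(\tau(z,\rho')\le t\big)\le t^{-\rC}e^{-(1-\eta)I_t(\rho')} .
\end{equation}
(If the maximiser is less than $2$, the bound is trivial.) Let $t_2=\eps^dt$ and $t_1=t-t_2$. Every point $z$ satisfies $D(x,z)\ge(1-\eps)\rho$ or $D(y,z)\ge\eps\rho$. The semigroup property and the uniform upper bound on $\p$ yield
\[
\p_t(x,y)\le\rC t^{-2}\Big(P_x\big(\tau(x,(1-\eps)\rho)\le t_1\big)+P_y\big(\tau(y,\eps\rho)\le t_2\big)\Big).
\]
Since $I_{t_2}(\eps\rho)=I_t(\rho)$ and $I_{t_1}((1-\eps)\rho)\ge(1-\eps)^2I_t(\rho)$, the upper bound follows.

\smallskip\noindent\emph{Lower bound.} Let $H$ be the time at which $\LB$ hits $\overline B(y,t^A)$, with $A$ large. By the strong Markov property, continuity and Lemma \ref{l:near},
\begin{equation}\label{hit}
\p_t(x,y)\ge\rC^{-1}P_x(H\le t-t^2).
\end{equation}
For $x$ outside this ball, $G_\lambda(x,y)\le\rC\log(1/t)E_x[e^{-\lambda H}]$ by Lemma \ref{l:green}(a). Also $H\ge\tau(x,(\rho-\rC t^{A\alpha})_+)$. So Theorem \ref{th:green} shows that, for every $\eta'>0$ and $2\le\lambda\le t^{-2}$,
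\begin{equation}\label{laplace}
\big|\log E_x[e^{-\lambda H}]+\kappa\rho\lambda^{1/d}\big|\le\eta'\rho\lambda^{1/d}+\rC_0\log(1/t).
\end{equation}

We finish by the tilting argument behind de Bruijn's Tauberian theorem \cite[Section 4.12]{BGT}. Let $s=(1-2\eps)t$, let $\lambda_*$ be the maximiser defining $I_s(\rho)$, and put $n=\lambda_*s$. Then $\kappa\rho\lambda_*^{1/d}=dn$ and $I_s(\rho)=(d-1)n$. As $d>2$, we have $\lambda_*\le\frac12t^{-2}$ for $t$ small.

Suppose first that $n\ge(\rC_0/\eta')\log(1/t)$. For $v\in[\frac12,2]$, \eqref{laplace} reads
\[
\log E_x[e^{-v\lambda_*H}]=-dnv^{1/d}+O(\eta'n).
\]
Let $\widetilde P$ have density proportional to $e^{-\lambda_*H}$. Chernoff's bound with $v=1\pm\eps^2$ gives
\[
\widetilde P(|H/s-1|>\eps)\le2\exp\big(-n(\eps^3-O(\eps^4)-O(\eta'))\big)\le\tfrac12,
\]
provided $\eps$ is small, $\eta'\ll\eps^3$ and $t$ is small. Hence
\[
P_x(H\le(1+\eps)s)\ge\tfrac12e^{(1-\eps)n}E_x[e^{-\lambda_*H}]\ge\tfrac12e^{-(1+O(\eps))I_t(\rho)} .
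\]

Suppose next that $n<(\rC_0/\eta')\log(1/t)$. Take $\lambda=\rC_1s^{-1}\log(1/t)$. Then $\kappa\rho\lambda^{1/d}=dn^{1-1/d}(\lambda s)^{1/d}$. For $\rC_1$ large, \eqref{laplace} therefore gives $E_x[e^{-\lambda H}]\ge2e^{-\lambda s}$. It follows that $P_x(H\le s)\ge e^{-\lambda s}=t^{\rC_1}$.

In both cases \eqref{hit} gives the lower bound, since $(1+\eps)s\le t-t^2$.
\end{proof}

\subsection{A hurried Liouville Brownian motion follows a geodesic}

\begin{proof}[Proof of Corollary \ref{cor:geo}]
Put $\rho=D(x,\partial U)$ and $d'=d/(d-1)$. Integrate the lower bound of Theorem \ref{th:heat} over a small ball outside $U$, near a closest point of $\partial U$. This shows that the conditioning event has probability at least $\exp(-(\mathfrak c\rho^{d'}+o(1))t^{1-d'})$. By \eqref{chernoff}, we may then neglect the event $\tau(x,2\rho)\le t$.

Fix $n$. Let $\Delta_k$ be the largest $D$-distance from $\LB_{(k-1)t/n}$ reached during $[(k-1)t/n,kt/n]$. By \eqref{chernoff} and the Markov property,
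\[
P_x\big(\tau(x,2\rho)>t,\ \Delta_k\ge\delta_k\text{ for }1\le k\le n\big)\le\exp\Big(-\Big(\frac{\mathfrak c}n\sum_k(n\delta_k)^{d'}-o(1)\Big)t^{1-d'}\Big).
\]
Sum over a fine finite grid of values $(\delta_k)$. For each $\eps>0$, the conditional probability that $\frac1n\sum(n\Delta_k)^{d'}\le\rho^{d'}+\eps$ tends to $1$. On the conditioning event we also have $\frac1n\sum n\Delta_k\ge\rho$. By strict convexity, $n\Delta_k\to\rho$ in conditional probability for every $k$.

Letting $n\to\infty$ and using the Arzel\`a--Ascoli theorem, we see that $(\LB_{st})_{s\le1}$ is close, with conditional probability tending to $1$, to a path from $x$ which is $\rho$-Lipschitz for $D$ and meets $\partial U$. Such a path is a constant speed geodesic from $x$ to $\partial U$.
\end{proof}

\subsubsection*{Conclusion}

The Liouville Dirichlet form does carry the Liouville metric. Its intrinsic metric misses it because that notion is tied to the Gaussian rate $\lambda^{1/2}$, whereas the resolvent decays at rate $\lambda^{1/d}$. Our argument does not compute $\kappa$, whose value depends on the normalisation of $D$, and it does not optimise the powers of $t$ in Theorem \ref{th:heat}. We have treated only the plane and $\gamma<2$.

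\appendix

\section{Index of notations}\label{a:index}

\begin{itemize}
\item $X$, $h$: massive and whole-plane GFF; $M$, $D$: Liouville measure and metric.
\item $F$: additive functional; $T_U$, $T(x,\rho)$: Brownian exit times; $\tau(x,\rho)=F(T(x,\rho))$.
\item $G^U_\lambda$: massive Green kernel; $\Phi^U_\lambda=\lambda^{-1/d}\log_+(1/G^U_\lambda)$; $r_\lambda=\lambda^{-2/(\alpha d)}$.
\item $g^S$, $q(S)$: rescaled field and scale factor of a square; $\sigma(S)$: its size.
\item $J=10^4$; $\Omega_S$: barrier of the tile $S$.
\item $c_0,C_0$: constants of Proposition \ref{p:crude}; $c_1=c_0/(4C_0)$.
\end{itemize}

\section{Proofs of the auxiliary lemmas}\label{a:lemmas}

\begin{proof}[Proof of Lemma \ref{l:dec}]
Let $\mathring h$ be a Dirichlet GFF, and let $\phi,\phi'$ have Dirichlet norm at most $Y'$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{CM}
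\Pb(\mathring h+\phi\in E)\le e^{2Y'^2}\,\Pb(\mathring h+\phi'\in E)^{1/2}.
\end{equation}

(i) Given $\mathcal G$, the field on $\D_{1/4}$ agrees with $\mathring h+\phi$, where $\phi$ is $\mathfrak h$ times a fixed cutoff supported in $\D_{1/3}$. Choose $Y'$ such that $\|\phi\|_\nabla\le Y'$ with probability at least $1-p_0/2$, and also whenever $\sup_{\D_{1/3}}|\mathfrak h|\le Y$. An event of probability at least $p_0$ has conditional probability at least $p_0/2$ for some $\phi$ of norm at most $Y'$. By \eqref{CM}, its conditional probability is bounded below for all of them.

(ii) Work modulo constants. By the Markov property, $h=\mathring h_i+\mathfrak h_i$ in $2aS_i$. Here the $\mathring h_i$ are independent Dirichlet fields, independent of the harmonic functions $\mathfrak h_i$. Put
\[
Y_i=\int_{\frac32aS_i}|\nabla\mathfrak h_i|^2 .
\]
By scaling, the $Y_i$ have a common law, with finite mean $C(a)$. The sum $\sum Y_i$ is the squared $L^2$ norm of a centred Gaussian vector field. Its covariance operator is dominated by that of $\nabla h$, and so has norm at most $2\pi$. Its trace is $C(a)n$. Diagonalising, we get
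\[
\E\Big[\exp\Big(\frac1{8\pi}\sum_iY_i\Big)\Big]\le e^{C(a)n}.
\]
Hence, for $Y$ large, at least half of the $Y_i$ are at most $Y$, except with probability $(\eps/2)^n$. We may also assume $\Pb(Y_i\le Y)\ge\frac12$.

On $\{Y_i\le Y\}$, the field on $aS_i$ agrees modulo constants with $\mathring h_i+\phi$, where $\|\phi\|_\nabla\le Y'(a,Y)$. For some such $\phi$ the conditional probability of $h^{S_i}\notin E$ is at most $2p$. By \eqref{CM} it is at most $C(a,Y)p^{1/2}$ for all of them. These events are conditionally independent, so
\[
\Pb(h^{S_i}\notin E\text{ for all }i)\le(\eps/2)^n+\big(C(a,Y)p^{1/2}\big)^{n/2}.
\]
This is at most $\eps^n$ for $p$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:sparse}]
The count below is of the type used for well-separated pair decompositions \cite{CK}. All distances are in the sup norm.

Go through the squares $S$ in order of increasing side. Select $S'$ or $S''$ if its $10$-fold dilate is disjoint from those of the squares already selected. Let $Z$ be the set of centres of the selected squares. If nothing is selected for $S$, then $Z$ has a point within $10|S|$ of each of $z_{S'}$ and $z_{S''}$. These two points are at least $20|S|$ apart, and lie within $(A+10)|S|$ of $z_S$.

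Order $Z$ as $z_1,z_2,\dots$, taking each $z_k$ at maximal distance $\delta_k$ from its predecessors, with $\delta_1=\infty$. The $\delta_k$ decrease, and every point of $Z$ is within $|S|$ of some $z_k$ with $\delta_k>|S|$. So two distinct such points lie within $(A+11)|S|$ of $z_S$. The later one, $z_k$, satisfies
\[
|S|<\delta_k\le2(A+11)|S|,\qquad\|z_S-z_k\|_\infty\le(A+11)|S| .
\]
For a given $k$, at most $C(A)$ dyadic squares $S$ satisfy these conditions. Hence $n\le(1+C(A))\,\#Z$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} S. Andres, N. Kajino, Continuity and estimates of the Liouville heat kernel with applications to spectral dimensions, \emph{Probab. Theory Related Fields} 166 (2016).
\bibitem{AKKM} S. Andres, N. Kajino, K. Kavvadias, J. Miller, Two-sided heat kernel bounds for $\sqrt{8/3}$-Liouville Brownian motion, arXiv:2507.13269.
\bibitem{Ber} N. Berestycki, Diffusion in planar Liouville quantum gravity, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).
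\bibitem{BGT} N. Bingham, C. Goldie, J. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.
\bibitem{BHH} A. Boukricha, W. Hansen, H. Hueber, Continuous solutions of the generalized Schr\"odinger equation and perturbation of harmonic spaces, \emph{Exposition. Math.} 5 (1987).
\bibitem{CK} P. Callahan, S. R. Kosaraju, A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields, \emph{J. ACM} 42 (1995).
\bibitem{CZ} K. L. Chung, Z. Zhao, \emph{From Brownian Motion to Schr\"odinger's Equation}, Springer, 1995.
\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap, H. Falconet, Tightness of Liouville first passage percolation for $\gamma\in(0,2)$, \emph{Publ. Math. IH\'ES} 132 (2020).
\bibitem{DD} J. Ding, A. Dunlap, Subsequential scaling limits for Liouville graph distance, \emph{Comm. Math. Phys.} 376 (2020).
\bibitem{DG1} J. Ding, E. Gwynne, The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds, \emph{Comm. Math. Phys.} 374 (2020).
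\bibitem{DG2} J. Ding, E. Gwynne, Uniqueness of the critical and supercritical Liouville quantum gravity metrics, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{DG3} J. Ding, E. Gwynne, Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity, \emph{Sci. China Math.} 66 (2023).
\bibitem{DZZ} J. Ding, O. Zeitouni, F. Zhang, Heat kernel for Liouville Brownian motion and Liouville graph distance, \emph{Comm. Math. Phys.} 371 (2019).
\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, Weak LQG metrics and Liouville first passage percolation, \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{GRV1} C. Garban, R. Rhodes, V. Vargas, Liouville Brownian motion, \emph{Ann. Probab.} 44 (2016).
\bibitem{GRV2} C. Garban, R. Rhodes, V. Vargas, On the heat kernel and the Dirichlet form of Liouville Brownian motion, \emph{Electron. J. Probab.} 19 (2014), no. 96.
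\bibitem{GM1} E. Gwynne, J. Miller, Local metrics of the Gaussian free field, \emph{Ann. Inst. Fourier} 70 (2020).
\bibitem{GM2} E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$, \emph{Invent. Math.} 223 (2021); arXiv:1905.00383.
\bibitem{GP} E. Gwynne, J. Pfeffer, KPZ formulas for the Liouville quantum gravity metric, \emph{Trans. Amer. Math. Soc.} 375 (2022).
\bibitem{Kir} B. Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994).
\bibitem{MRVZ} P. Maillard, R. Rhodes, V. Vargas, O. Zeitouni, Liouville heat kernel: regularity and bounds, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).
\bibitem{MQ} J. Miller, W. Qian, The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions, \emph{Probab. Theory Related Fields} 177 (2020).
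\bibitem{OAI} OpenAI, Metric-measure limits of subcritical FK and spanning-tree planar maps, preprint, 2026, github.com/openai/math.
\bibitem{Shen} Z. Shen, On fundamental solutions of generalized Schr\"odinger operators, \emph{J. Funct. Anal.} 167 (1999).
\bibitem{Var} S. R. S. Varadhan, On the behavior of the fundamental solution of the heat equation with variable coefficients, \emph{Comm. Pure Appl. Math.} 20 (1967).
\end{thebibliography}

\end{document}
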